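\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ent}{\mathbf H}
\newcommand{\mi}{\mathbf I}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bt}{\mathbf t}

\title{Short segments of linear recurring sequences\\ via additive combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How long must a segment of a shift register sequence of order $n$ be before it is guaranteed to be balanced? The classical bound needs length about $2^{n/2}$, and a theorem of Bourgain and Chang reaches $2^{\delta n}$ for every fixed $\delta>0$. We show that length $2^{n^{1/2+\eta}}$ suffices, for every $\eta>0$ and every non-degenerate binary recurrence. This follows from an inverse theorem: any binary linear recurring sequence that has constant bias on a segment of this length is constant on an arithmetic progression with difference $2^{O(n^{1/2+\eta})}$. The exponent $1/2$ is best possible in both statements.

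The proof has two parts. Using the Polynomial Freiman--Ruzsa theorem, we show that bias forces an orbit of a linear map to visit a subspace of half the dimension often. We then show that such frequent visits force the suborbits along some progression into proper invariant subspaces.
\end{abstract}

\section{Introduction}

This paper determines, up to an arbitrarily small loss in the exponent, the length at which segments of non-degenerate binary linear recurring sequences become balanced. The tool is \emph{approximate duality}, the principle that a biased inner product is explained by a pair of orthogonal subspaces. Our main technical contribution is a way to turn these subspaces, which have no relation to the recurrence, into invariant ones.

All logarithms are to base $2$, and all intervals are intervals of integers.

\subsection{Linear recurring sequences and their segments}

A sequence $s=(s_t)_{t\in\Z}$ over $\F_2$ has \emph{order at most $n$} if
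\[s_{t+n}=c_{n-1}s_{t+n-1}+\dots+c_1s_{t+1}+s_t\qquad\text{for all }t.\]
Equivalently, $s_t=\ip{b,T^tv}$ for some $T\in\GL_n(\F_2)$ and $b,v\in\F_2^n$. The \emph{characteristic polynomial} of the recurrence is $x^n+c_{n-1}x^{n-1}+\dots+c_1x+1$. If it is primitive and $s\ne0$, then $s$ is an \emph{m-sequence}: it has period $2^n-1$, and $s_t=\operatorname{Tr}(a\theta^t)$ for a generator $\theta$ of $\F_{2^n}^*$. For a finite interval $I$ put
\[\bias(s,I)=\frac1{|I|}\Big|\sum_{t\in I}(-1)^{s_t}\Big|.\]

An m-sequence is almost perfectly balanced over a full period, but only a tiny part of a period is ever used. Bounding the bias of short segments is an old problem; see \cite[Chapter 8]{LN} and \cite{EPSW}. The estimates of Korobov and Niederreiter give $\bias(s,I)=O(n2^{n/2}/|I|)$ for a segment of one period of an m-sequence. This is trivial when $|I|\le 2^{n/2}$. Bourgain and Chang \cite{BC} used the sum-product theorem to obtain cancellation for $|I|\ge2^{\delta n}$, with $\delta>0$ fixed, and Bourgain \cite{Bou} made this method quantitative. To our knowledge no estimate $\bias(s,I)=o(1)$ was known for all m-sequences when $|I|\le2^{n^{1-c}}$, for any $c>0$.

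Our main result makes no assumption on the recurrence.

\begin{thm}[Main]\label{thm:main}
For every $\eta>0$ there is a constant $C$ with the following property. Let $s$ be a binary sequence of order at most $n$, let $0<\eps\le1/2$, and put
\[Q=2^{Cn^{1/2+\eta}\sqrt{\log(1/\eps)}}.\]
If $\bias(s,I)\ge\eps$ for an interval with $|I|\ge Q$, then $s$ is constant on a progression $r+q\Z$ with $1\le q\le Q$.
\end{thm}

Such progressions are ruled out by a non-degeneracy condition on the roots.

\begin{cor}\label{cor:main}
For every $\eta>0$ there is $c>0$ with the following property. Let $s\ne0$ satisfy a recurrence whose characteristic polynomial has degree $n$ and distinct roots. Let $R$ be the least multiplicative order of a root or of a quotient of two distinct roots. Then for every interval $I$,
\[\bias(s,I)\le 2\cdot2^{-c\,(\log\min\{|I|,R\})^2/n^{1+\eta}}.\]
\end{cor}

For an m-sequence with $n\ge2$ we have $R\ge(2^n-1)/(2^{n/2}-1)>2^{n/2}$. So \emph{every} segment of length at least $2^{n^{1/2+\eta}}$ has bias $O(2^{-cn^\eta})$, for $0<\eta<1/2$. Applying this to sums of shifts of $s$ shows that each pattern of $k\le n$ bits occurs in the segment with frequency $2^{-k}+O(2^{-cn^\eta})$. For $|I|\ge2^{\delta n}$ the saving in \cite{BC} is stronger than ours; the gain here is in the range of lengths.

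\begin{rem}
The exponent $1/2$ cannot be lowered. Let $s$ be the termwise product of m-sequences of orders $m\ge3$ and $m+1$, with roots $\theta^{2^i}$ and $\phi^{2^j}$. Their periods are coprime. Hence $s$ satisfies a recurrence with the $n=m(m+1)$ distinct roots $\theta^{2^i}\phi^{2^j}$, and $R>2^{m/2}$. It follows, as in the proof of Corollary~\ref{cor:main}, that $s$ is not constant on any progression with $q\le2^{m/2}$. Yet at most a third of the terms in a period are ones, so $s$ has bias at least $1/3$ on any whole number of periods. This example is not an m-sequence, and we do not claim that the threshold is optimal for m-sequences alone.
\end{rem}

\subsection{Additive combinatorics and the Polynomial Freiman--Ruzsa theorem}

Write $\ent$ for Shannon entropy and $\mi$ for mutual information. The \emph{Ruzsa distance} of random vectors $X,Y$ in $\F_2^n$ is $d[X;Y]=\ent(X'+Y')-\frac12\ent(X)-\frac12\ent(Y)$, where $X',Y'$ are independent copies of $X,Y$. We use two results from the work of Gowers, Green, Manners and Tao.

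\begin{thm}[Entropic PFR {\cite[Theorem 1.8]{GGMT}}]\label{thm:pfr}
For all $X,Y$ there is a subspace $E$ with $d[X;U_E]\le6\,d[X;Y]$, where $U_E$ is uniform on $E$.
\end{thm}

\begin{thm}[Entropic Balog--Szemer\'edi--Gowers {\cite[Lemma A.2]{GGMT}}]\label{thm:bsg}
Let $A,B$ be jointly distributed, and let $A_z,B_z$ denote them conditioned on $A+B=z$. Then
\[\E_{z\sim A+B}\,d[A_z;B_z]\le3\,\mi(A;B)+2\ent(A+B)-\ent(A)-\ent(B).\]
\end{thm}

\subsection{Approximate duality and invariant subspaces}

Approximate duality was introduced by Ben-Sasson and Zewi \cite{BZ}. It asks for large subsets of two sets on which a biased inner product becomes constant. Ben-Sasson, Lovett and Zewi \cite{BLZ} derived subsets of density $2^{-O(n/\log n)}$ from PFR. Doron and Goodman \cite{DG} recently obtained density $2^{-O(n^{1-c}\log^c(1/\eps))}$ for bias $\eps$ and an absolute constant $c>0$. We need the exponent of $n$ to be close to $1/2$, so we prove the following version.

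\begin{lem}[Approximate duality]\label{lem:ad}
For every $\eta>0$ there is $C$ with the following property. Let $X,Y$ be independent in $\F_2^n$ with $|\E(-1)^{\ip{X,Y}}|\ge\eps$, where $0<\eps\le1/2$. Then there are a subspace $W$ and vectors $x_0,y_0$ such that
\[\Pr[X\in x_0+W],\ \Pr[Y\in y_0+W^\perp]\ \ge\ 2^{-Cn^{1/2+\eta}\sqrt{\log(1/\eps)}}.\]
\end{lem}

The second ingredient is in the spirit of the Skolem--Mahler--Lech theorem. It is important that $\log Q$ is almost linear in $\log(1/\alpha)$.

\begin{lem}[Main technical lemma]\label{lem:orbit}
For every $\eta>0$ there are $c,C>0$ with the following property. Let $T\in\GL_n(\F_2)$, $v\in\F_2^n$, $0<\alpha\le1/2$ and $N\ge Q=2^{Cn^\eta\log(1/\alpha)}$. Suppose that a subspace of dimension at most $0.6n$ contains $T^tv$ for at least $\alpha N$ values $t\in[0,N)$. Then for some $1\le q\le Q$,
\[\dim\operatorname{span}\{T^{qt}v:t\in\Z\}\le(1-c)n.\]
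\end{lem}

\subsection{Proof overview}

\paragraph{From the two lemmas to the main theorem.}
The term $s_{t+u}$ is the inner product of $T^tv$ and $(T^\top)^ub$. If $s$ is biased, Lemma~\ref{lem:ad} shows that one of these two orbits often visits a subspace of dimension about $n/2$. By Lemma~\ref{lem:orbit}, the order of $s$ drops by a constant factor on each residue class modulo some $q$. One class is still biased, and we repeat.

\paragraph{Approximate duality.}
As in \cite{BLZ}, we take repeated sums inside the large spectrum until growth stalls, and then apply Balog--Szemer\'edi--Gowers and PFR. To keep the loss small we must react as soon as the entropy fails to double. Cohen and Zakharov \cite{CZ} treat this regime for independent summands. Our summands are dependent, because their sum must stay in the spectrum. We handle them by adapting the sum and fibre moves of \cite{GGMT}; this step uses characteristic $2$.

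\paragraph{Invariant subspaces.}
Suppose the orbit often visits $K$. We intersect $K$ with its images under $T$ as long as this lowers the dimension substantially. When it does not, the images overlap, and we take a subspace $W$ that best captures the overlap. A small sample of the images nearly determines $W$. The translation argument of Croot and Sisask \cite{CS} then gives many $h$ with $T^hW$ close to $W$. The pigeonhole principle gives $q$ such that this holds for all of $h=q,2q,\dots,\mathrm{poly}(n)\,q$. This puts $W$ close to a $T^q$-invariant subspace, which we factor out.

\paragraph{Paper organization.}
Section~\ref{sec:ad} proves Lemma~\ref{lem:ad}, and Section~\ref{sec:orbit} proves Lemma~\ref{lem:orbit}. The two are independent. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Bounds on approximate duality}\label{sec:ad}

\paragraph{Spectral preliminaries.}
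The \emph{spectral function} of a random vector $X$ is $\psi(y)=(\E(-1)^{\ip{X,y}})^2$, defined on the dual space. Thus $0\le\psi\le1=\psi(0)$ and $\psi(y)=\E(-1)^{\ip{\xi,y}}$, where $\xi$ is the sum of two independent copies of $X$. This formula, with Jensen's inequality, gives three facts.
\begin{itemize}
\item[(S1)] $\sum_{y,y'}f(y)f(y')\psi(y+y')\ge(\sum_yf(y)\psi(y))^2$ for every real function $f$.
\item[(S2)] $\E\psi(Y_1+\dots+Y_{2j})\ge(\E\psi(Y_1))^{2j}$ for independent, identically distributed $Y_i$.
\item[(S3)] The average of $\psi$ on a subspace $E$ is the collision probability of $X$ modulo $E^\perp$. Its average on a coset of $E$ is no larger.
\end{itemize}
Put $\Lambda_K=\{y:\psi(y)\ge2^{-K}\}$, and let $k(Y)=\E\log(1/\psi(Y))$ for a random vector $Y$.

The goal of this section is the following statement.

\begin{prop}\label{prop:spec}
For every $\eta>0$ there is $C$ with the following property. Let $\psi$ be a spectral function on a space of dimension at most $n$. Suppose that $K\ge1$ and $\log|\Lambda_K|\ge M\ge Cn^\eta K$. Then the average of $\psi$ on some nonzero subspace $E$ is at least $2^{-\lambda\dim E}$, where $\lambda=Cn^\eta K/M$.
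\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:ad}]
Let $L=\log(1/\eps)$. If $L\ge n$, take $W=0$. Otherwise put $K=2L+4\le6L$ and $M=6Cn^{1/2+\eta}\sqrt L$, with $C$ from Proposition~\ref{prop:spec}. Then $M\ge Cn^\eta K$ and $\lambda n\le\sqrt{nL}$.

For a suitable sign $\sigma$, the set $A=\{x:\sigma\,\E(-1)^{\ip{x,Y}}\ge\eps/2\}$ contains $X$ with probability at least $\eps/2$. Starting from the whole space, we maintain an affine subspace $x_0+W$ with
\[\Pr[X\in A\cap(x_0+W)]\ge(\eps/2)\,2^{-\lambda\operatorname{codim}W}.\]
If some coset of $W^\perp$ contains $Y$ with probability at least $2^{-M}\eps/4$, we are done.

Otherwise let $X'$ be $X$ conditioned on the displayed event. Let $\psi$ be the spectral function of $X'+x_0$ on $W^*=\F_2^n/W^\perp$. Since $X'\in A$, we have $\E\sqrt{\psi(Y)}\ge\eps/2$. So the class of $Y$ lies in $\Lambda_K$ with probability at least $\eps/4$, and hence $|\Lambda_K|\ge2^M$. By Proposition~\ref{prop:spec} and (S3), some affine subspace of codimension $d\ge1$ in $x_0+W$ contains $X'$ with probability at least $2^{-\lambda d}$. We pass to it and continue. The process stops at the latest when $W=0$.
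\end{proof}

Proposition~\ref{prop:spec} follows from two applications of a weaker statement, one of them in the dual space.

\begin{prop}\label{prop:fill}
For every $\eta>0$ there is $C$ such that, under the hypotheses of Proposition~\ref{prop:spec}, there are $K'\ge1$ and an affine subspace of dimension $w\ge1$ that contains at least $2^{0.9w}$ points of $\Lambda_{K'}$, with $K'/w\le Cn^\eta K/M$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
Take $C,K',w$ from Proposition~\ref{prop:fill}. Among the affine subspaces $L$ of the one it provides, choose one that maximizes
\[\frac{|\Lambda_{K'}\cap L|}{|L|}\,2^{-(w-\dim L)/4}.\]
The maximum is at least $2^{-0.1w}$, so $\dim L\ge0.6w$. Write $L=y_0+E$, and let $Y$ be uniform on $\Lambda_{K'}\cap L$. By maximality, $Y$ lies in any affine subspace of codimension $d$ in $L$ with probability at most $2^{-3d/4}$. Let $\varphi$ be the spectral function of $Y+y_0$ on $E^*$. By (S3), the sum of $\varphi$ over any affine subspace of dimension $d$ is at most $2^{d/4}$.

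Put $\Gamma=2Cn^\eta$. We claim that $|\{\varphi\ge2^{-i}\}|\le2^{\Gamma i}$ for all $i\ge1$. If not, Proposition~\ref{prop:fill} applied to $\varphi$ gives an affine subspace of some dimension $d\ge1$ with $2^{0.9d}$ points where $\varphi\ge2^{-d/2}$. This contradicts the bound $2^{d/4}$.

For $j=\lceil\Gamma\rceil+1$ we therefore have
\[\sum_x\varphi(x)^j\le\sum_{i\ge1}2^{\Gamma i-j(i-1)}\le2^j.\]
By Fourier inversion, the sum of $2j$ independent copies of $Y$, which lies in $E$, takes each value with probability at most $2^j/|E|$. By (S2), the mean of $\psi$ at this sum is at least $2^{-2jK'}$. So the average of $\psi$ on $E$ is at least $2^{-3jK'}$. Finally $3jK'/\dim E=O_\eta(n^{2\eta}K/M)$, and $\eta$ was arbitrary.
\end{proof}

It remains to prove Proposition~\ref{prop:fill}. We keep sums inside the spectrum with a coupling obtained by matrix scaling \cite{Sin}.

\begin{claim}\label{clm:couple}
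If $k(Y)<\infty$, there is an exchangeable pair $(Y,Y')$, each with the law of $Y$, such that $\mi(Y;Y')+k(Y+Y')\le2k(Y)$.
\end{claim}

\begin{proof}
Let $P$ be the law of $Y$. Over positive functions $u$ on its support, minimize
\[\tfrac12\sum_{y,y'}P(y)P(y')\psi(y+y')u(y)u(y')-\sum_yP(y)\ln u(y).\]
The minimum is attained, since $\psi\ge0$ and $\psi(0)=1$. Setting the derivatives to zero shows that the symmetric function $P(y)P(y')\psi(y+y')u(y)u(y')$ is a probability distribution with both marginals $P$. Under it, $\mi(Y;Y')+k(Y+Y')=2\,\E\log u(Y)$. By (S1), $\E[u(Y)\psi(Y)]\le1$. Jensen's inequality then gives $\E\log u(Y)\le k(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
We may assume $\eta\le1/2$, and it suffices to prove the statement with $n^{2\eta}$ in place of $n^\eta$. Fix $\delta=1/20000$ and $j_0=\lceil\log(32/\eta)/\log(1+\delta)\rceil$. Choose an integer $r$ with $4^{j_0}\cdot32/(\eta r)\le\delta/2$. The constant $C$ will be large in terms of these.

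\medskip\noindent\textbf{Step 1: the entropy fails to double.}
Let $Y_0$ be uniform on $\Lambda_K$, and let $Y_{i+1}=Y_i+Y_i'$, using Claim~\ref{clm:couple}. Then $k(Y_i)\le2^iK$. Take the first $i$ with $\ent(Y_{i+1})\le2^{1-\eta}\ent(Y_i)$. Put $h=\ent(Y_i)$ and $K_1=2^iK$. Since $2^{(1-\eta)i}M\le h\le n$,
\begin{equation}\label{eq:ratio}
K_1/h\le2^{\eta i}K/M\le n^{2\eta}K/M\le1/C.
\end{equation}

\medskip\noindent\textbf{Step 2: sums and fibres.}
A \emph{state} consists of random vectors $X,Z$ and an auxiliary random variable $\Omega$. Its parameters are
\[a=\ent(X|\Omega),\quad z=\ent(Z|\Omega),\quad c=\ent(X+Z|\Omega)-z,\quad e=\mi(X;Z|\Omega)+k(X).\]
Always $c\ge-e$. We start from $(X,Z)=(Y_i,Y_i')$ with $\Omega$ constant. Here $a=z=h$, $c\le(2^{1-\eta}-1)h\le(1-\eta)h$ and $e\le3K_1$.

We now describe the passage to the next state. All constructions and entropies are conditional on $\Omega$, which we omit from the notation. Given $Z$, sample $(X,X')$ by Claim~\ref{clm:couple}. Given $(X,X')$, let $Z'$ be a conditionally independent copy of $Z$. Then $(X',Z')$ has the law of $(X,Z)$, and the joint law of all four is invariant under swapping $X$ and $X'$. Also
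\begin{equation}\label{eq:four}
\ent(X,X',Z,Z')=2\ent(X,X',Z)-\ent(X,X')\ge2a+2z-4e,
\end{equation}
because $\ent(X,X',Z)\ge z+2\ent(X|Z)-2k(X)=z+2a-2e$. In particular $\mi(X,X';Z,Z')\le4e$. Put
\[W=X+X',\quad Y=Z+Z',\quad U=X+Z,\quad S=W+Y,\quad J=\mi(U;W|S).\]
Consider the two states $(W,Y,\Omega)$ and $(X,Z,(\Omega,W,Y))$, and mark their parameters by $'$ and $''$. The chain rule and \eqref{eq:four} give
\begin{align*}
a'+a''&\ge\ent(X,X'|Y)\ge2a-4e,\\
2z\ge z'+z''&\ge\ent(Z,Z'|W)\ge2z-4e,\\
(c'+z')+(c''+z'')&=\ent(S)+\ent(U|S,W)=\ent(U,X'+Z')-J\le2(c+z)-J.
\end{align*}
Both $\mi(W;Y)$ and $\mi(X;Z|W,Y)$ are at most $\mi(X,X';Z,Z')$, and $k(W)\le2e$. So $e',e''\le6e$. The next state is one of these two, chosen by a fair coin that is recorded in $\Omega$. Its parameters are the averages, and satisfy
\[a_{\rm new}\ge a-2e,\qquad z_{\rm new}\le z,\qquad c_{\rm new}\le c-J/2+2e,\qquad e_{\rm new}\le6e.\]

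Perform $r$ passages. The values of $e$ add up to at most $\bar e=4\cdot6^rK_1$. By \eqref{eq:ratio} we may assume that $\bar e/h$ is as small as we wish. The values of $J$ add up to at most $2(h+2\bar e)\le4h$. So some state has
\[J\le4h/r,\qquad a\ge h-2\bar e,\qquad z\le h,\qquad c\le(1-\eta)h+2\bar e.\]
For this state $\ent(U|S)\le z+c\le2h$ and $k(W)\le2\bar e$. By \eqref{eq:four},
\[\ent(W|S)\ge\ent(X|U,X',Z')\ge\ent(X,Z|X',Z')-\ent(U)\ge a-c-4e\ge\eta h/2.\]
Swapping $X$ and $X'$ fixes $S$ and exchanges $U$ with $U+W$. Hence $U$ and $U+W$ have the same law given $(\Omega,S)$.

Now fix a value of $(\Omega,S)$ at which the conditioned variables satisfy
\[\ent(W)-\frac\eta{16}\ent(U)-\frac{\eta r}{32}\mi(U;W)-\frac{\eta h}{16\bar e}k(W)\ge\frac{\eta h}8.\]
Such a value exists because the inequality holds on average. Writing $g=\ent(W)$, we have obtained a pair $(U,W)$ in which $U+W$ has the law of $U$, and
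\begin{equation}\label{eq:pair}
g\ge\frac{\eta h}8,\qquad\ent(U)\le\frac{16g}\eta,\qquad\mi(U;W)\le\frac{32g}{\eta r},\qquad k(W)\le\frac{16\bar eg}{\eta h}.
\end{equation}

\medskip\noindent\textbf{Step 3: the entropy stalls.}
Let $(U_0,W_0)=(U,W)$. Given $U_j$, sample $(W_j,W_j')$ by Claim~\ref{clm:couple}, and put $W_{j+1}=W_j+W_j'$ and $U_{j+1}=U_j+W_j$. By induction, both $U_j$ and $U_j+W_j$ have the law of $U$. So $\ent(W_j)\le2\ent(U)\le32g/\eta$ for every $j$.

Let $f_j=\mi(U_j;W_j)+k(W_j)$. Then
\[\mi(W_j;W_j')+\mi(U_j;W_j,W_j')=2\,\mi(U_j;W_j)+\mi(W_j;W_j'|U_j)\le2f_j.\]
Since $\ent(U_{j+1})=\ent(U_j)$, we have $\mi(U_{j+1};W_{j+1})\le\mi(U_j;W_j,W_j')$. Hence $f_{j+1}\le4f_j$. By \eqref{eq:pair} and the choice of $r$ and $C$, it follows that $f_j\le\delta g$ for $j\le j_0$.

Take the first $j$ with $\ent(W_{j+1})\le(1+\delta)\ent(W_j)$. Then $j\le j_0$. Put $(A,B)=(W_j,W_j')$ and $g_1=\ent(A)\ge g$. We have
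\[\mi(A;B)\le2\delta g_1,\qquad\ent(A|A+B)\ge(1-3\delta)g_1,\qquad k(A)\le K_2:=2^{j_0}\cdot\frac{16\bar eg}{\eta h}.\]
Note that $K_2\ge1$ and $K_2/g_1=O_\eta(K_1/h)$.

\medskip\noindent\textbf{Step 4: applying PFR.}
Theorem~\ref{thm:bsg} gives $\E_z\,d[A_z;B_z]\le8\delta g_1$. By averaging, some $z$ satisfies
\[\ent(A_z)-\frac{d[A_z;B_z]}{32\delta}-\frac{g_1\,k(A_z)}{4K_2}\ge\frac{g_1}3.\]
Put $g_2=\ent(A_z)\ge g_1/3$. Then $k(A_z)\le4K_2g_2/g_1$. Theorem~\ref{thm:pfr} gives a subspace $E$, of dimension $w$ say, with $d[A_z;U_E]\le192\delta g_2\le0.01g_2$.

Let $\pi$ be the quotient map by $E$. We have $\ent(A_z+U_E)=\ent(\pi A_z)+w\ge\max\{g_2,w\}$. This yields $|w-g_2|\le0.02g_2$ and $\ent(\pi A_z)\le0.02g_2$. Hence $\ent(A_z|\pi A_z)\ge0.96w$. Also $w\ge20$ for large $C$, because $w=\Omega_\eta(h)$ and $h\ge C$.

Let $K'=400K_2g_2/g_1\ge1$. By Markov's inequality, $A_z\notin\Lambda_{K'}$ with probability at most $0.01$. If $\nu$ is the largest number of points of $\Lambda_{K'}$ in a coset of $E$, then
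\[0.96w\le\ent(A_z|\pi A_z)\le1+\log\nu+0.01w.\]
So $\nu\ge2^{0.9w}$. Finally $K'/w=O(K_2/g_1)=O_\eta(n^{2\eta}K/M)$ by \eqref{eq:ratio}.
\end{proof}

\section{From frequent visits to invariant subspaces}\label{sec:orbit}

In this section $V$ is a vector space over $\F_2$ of dimension at most $n$. We use the fact that for a fixed subspace $P$ the function $X\mapsto\dim(P\cap X)$ is \emph{supermodular}:
\[\dim(P\cap(X+X'))+\dim(P\cap X\cap X')\ge\dim(P\cap X)+\dim(P\cap X').\]

Lemma~\ref{lem:orbit} is proved by iterating the following proposition.

\begin{prop}\label{prop:inv}
Let $0<\beta\le1/20$, $\beta\le\theta\le0.6$ and $0<\alpha\le1/2$. There is $Q_0$, with $\log Q_0=O_\beta(\log^7(2n)\log(1/\alpha))$, for which the following holds. Let $T\in\GL(V)$, let $K\subseteq V$ be a subspace of dimension $\kappa\ge1$, and put $P_t=T^{-t}K$. Let $N\ge Q_0$ and $D\subseteq[0,N)$ with $|D|\ge\alpha N$. Suppose that a subspace $W_0$ of dimension $\kappa$ satisfies
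\[\E_{t\in D}\dim(P_t\cap W_0)\ge(\theta+\beta)\kappa.\]
Then there are $1\le q\le Q_0$ and a $T^q$-invariant subspace $U$ with $\dim(K\cap U)\ge\theta\dim U+\beta\kappa/2$.
\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:orbit}]
Fix $\beta\le1/20$ with $1/\log(1/(3\beta))\le\eta/2$. We maintain data $(V,T,v,K,N,\alpha)$ such that $D=\{t\in[0,N):T^tv\in K\}$ has at least $\alpha N$ elements. Write $\kappa=\dim K$, $\rho=\kappa/\dim V$ and $\theta=\max\{\rho,\beta\}$. Initially $\rho\le0.6$. We stop when $K=0$.

Call an integer $h$ \emph{popular} if $|D\cap(D+h)|\ge\beta\alpha^2N/2$. At most $\beta|D|^2$ pairs in $D^2$ have a difference that is not popular.

\medskip\noindent\emph{Case 1: some popular $h$ has $\dim(K\cap T^hK)\le(\theta+2\beta)\kappa$.}
Replace $K$ by $K\cap T^hK$ and $\alpha$ by $\beta\alpha^2/2$. This multiplies $\kappa$ and $\rho$ by at most $\theta+2\beta\le0.7$.

\medskip\noindent\emph{Case 2: there is no such $h$.}
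Then
\[\E_{t,t'\in D}\dim(P_t\cap P_{t'})\ge(1-\beta)(\theta+2\beta)\kappa\ge(\theta+\beta)\kappa.\]
So Proposition~\ref{prop:inv} applies with $W_0=P_{t'}$ for some $t'$, and gives $q$ and $U$. Choose $r\in[0,q)$ such that $D$ has density at least $\alpha$ in $[0,N)\cap(r+q\Z)$. Replace $V,T,v,K$ by $V/U$, $T^q$ and the images of $T^rv$ and $K$. Replace $N$ by the length of this progression, which is at least $N/(2q)$, and keep $\alpha$. Since $\theta\ge\rho$,
\[0\le\kappa_{\rm new}\le\kappa-\theta\dim U-\beta\kappa/2\le\rho\dim(V/U)-\beta\kappa/2.\]
Thus $\kappa$ and $\rho$ are multiplied by at most $1-\beta/2$, and $\dim(V/U)\ge(\beta/2)\dim V$. Moreover $\dim U\le\kappa/\beta$, so $\dim(V/U)\ge(1-\rho/\beta)\dim V$.

\medskip
Every step multiplies $\kappa$ and $\rho$ by at most $1-\beta/2$. So there are $O_\beta(\log 2n)$ steps, and $\rho\le\beta^2$ after the first $O_\beta(1)$ of them. These first steps reduce $\dim V$ by at most a constant factor. In the later steps the values $\rho/\beta$ are at most $\beta$ and add up to at most $2$. Hence the final space has dimension at least $cn$, with $c=c(\beta)>0$.

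Once $\rho\le\beta$, each use of Case 1 multiplies $\kappa$ by at most $3\beta$. So Case 1 occurs at most $O_\beta(1)+(\eta/2)\log n$ times. Each occurrence doubles $\log(1/\alpha)+\log(2/\beta)$. Thus $\log(1/\alpha)$ never exceeds $O_\beta(n^{\eta/2})$ times its initial value. For large $C$, the product of the numbers $2Q_0$ over all uses of Case 2 is therefore at most $Q$. This also ensures that $N\ge Q_0$ whenever Proposition~\ref{prop:inv} is used.

At the end $K=0$ and $D$ is nonempty. Return to the original space, and let $q\le Q$ be the product of the moduli used. We have found a $T^q$-invariant subspace of codimension at least $cn$ that contains $T^rv$ for some $r$. Its image under $T^{-r}$ contains every $T^{qt}v$.
\end{proof}

The proof of Proposition~\ref{prop:inv} needs two claims. The first belongs to the theory of almost invariant subspaces of Wagner \cite{Wag} and of Kazhdan and Polishchuk \cite{KP}. Those works assume closeness under a whole group, whereas we have it only for polynomially many powers.

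\begin{claim}\label{clm:round}
Let $S\in\GL(V)$ and $M>3n(n+1)$. Suppose that $W\cap S^jW$ has codimension at most $\Delta$ in $W$ for $0\le j<M$. Then some $S$-invariant subspace $U$ satisfies $\dim(U+W)-\dim(U\cap W)\le6\Delta$.
\end{claim}

\begin{proof}
Let $G(X)=\frac1M\sum_{j=0}^{M-1}\dim(S^jW\cap X)$ and $g(x)=\max_X\,(G(X)-x\dim X)$. The function $g$ is convex and piecewise linear, with at most $n$ breakpoints. So it is linear on some interval $[x-\gamma,x+\gamma]\subseteq[1/3,2/3]$ with $\gamma=1/(6(n+1))$.

Let $U$ attain $g(x)$, and put $d=\dim U-\dim(U\cap SU)$. Shifting the index $j$ shows that $G(SU)\ge G(U)-n/M$. Test $g(x+\gamma)$ with $U\cap SU$ and $g(x-\gamma)$ with $U+SU$. Supermodularity gives
\[2g(x)=g(x+\gamma)+g(x-\gamma)\ge2g(x)-n/M+2\gamma d.\]
Hence $d<1$, and $U$ is invariant.

Let $i=\dim(U\cap W)$. We have $G(U)\le i+\Delta$ and $G(W)\ge\dim W-\Delta$. Comparing $U$ with $W$ in the definition of $g(x)$ gives $x(\dim U-i)+(1-x)(\dim W-i)\le2\Delta$. Both $x$ and $1-x$ are at least $1/3$, so the claim follows.
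\end{proof}

For the second claim, keep the notation of Proposition~\ref{prop:inv} and define
\[F(X)=\frac1\kappa\,\E_{t\in D}\dim(P_t\cap X),\qquad\phi(x)=\max_X\Big(F(X)-\frac{x\dim X}\kappa\Big).\]
For $\bt=(t_1,\dots,t_m)\in\Z^m$, define $F_\bt$ and $\phi_\bt$ in the same way, averaging over $t_1,\dots,t_m$ instead of $D$. We have $0\le F,F_\bt\le1$. So for $x\ge\beta$, every maximizer of $\phi(x)$ or $\phi_\bt(x)$ has dimension at most $\kappa/\beta$. The next claim is an analogue for subspaces of Karger's sampling theorem for matroids \cite{Kar}.

\begin{claim}\label{clm:sample}
If $\beta\le y\le1$ and $\bt$ is uniform in $D^m$, then $\E\,\phi_\bt(y)\le\phi(y)+3m^{-1/3}/\beta$.
\end{claim}

\begin{proof}
Let $p=\lceil ym+m^{2/3}\rceil$. We maintain a chain $V=S_0\supseteq S_1\supseteq\dots\supseteq S_p$, initially with $S_j=0$ for $j\ge1$. Process the subspaces $P=P_{t_1},\dots,P_{t_m}$ in turn. On receiving $P$, simultaneously replace each $S_j$ with $j\ge1$ by $S_j+(P\cap S_{j-1})$. This preserves the chain.

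Let $b_j(i)$ be the sum of $\dim(P\cap S_j)$ over the first $i$ rounds, measured before each update. An update raises $\dim S_j$ by $\dim(P\cap S_{j-1})-\dim(P\cap S_j)$. So after $i$ rounds $\dim S_j=b_{j-1}(i)-b_j(i)$.

For any subspace $X$, an update raises $\dim(S_j\cap X)$ by at least
\[\dim(P\cap S_{j-1}\cap X)-\dim(P\cap S_j\cap X).\]
Summing over $1\le j\le p$ and over all rounds gives
\begin{equation}\label{eq:stack}
\sum_{i=1}^m\dim(P_{t_i}\cap X)\le p\dim X+b_p(m).
\end{equation}

Given the past, the mean of $\dim(P\cap S_j)$ is $\kappa F(S_j)\le y\dim S_j+\kappa\phi(y)$. Hence for $j\ge1$,
\[\E\,b_j(i+1)\le(1-y)\,\E\,b_j(i)+y\,\E\,b_{j-1}(i)+\kappa\phi(y).\]
Since $b_0(i)=i\kappa$, induction on $i$ gives
\[\E\,b_j(i)\le i\kappa\big(\phi(y)+\Pr[\mathrm{Bin}(i,y)\ge j]\big).\]
By Chebyshev's inequality, $\E\,b_p(m)\le m\kappa(\phi(y)+m^{-1/3})$. Applying \eqref{eq:stack} to a maximizer of $\phi_\bt(y)$ gives $\phi_\bt(y)\le(p/m-y)/\beta+b_p(m)/(m\kappa)$. As $p/m-y\le2m^{-1/3}$, the claim follows.
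\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
Let $\ell$ be the least integer with $2^\ell>3n(n+1)$, and put $\gamma=\beta^3/(300\ell)$.

\medskip\noindent\textbf{Choosing a subspace.}
The function $\phi$ is convex and non-increasing, and $\phi(\theta)-\phi(\theta+\gamma)\le\gamma/\beta$. Consider its second differences at the points $\theta+j\gamma$ with $1\le j<\lfloor\beta/(4\gamma)\rfloor$. There are at least $\beta/(8\gamma)$ of them, and their sum is at most $\gamma/\beta$. So one of these points $x$ satisfies
\begin{equation}\label{eq:second}
\phi(x+\gamma)+\phi(x-\gamma)-2\phi(x)\le8\gamma^2/\beta^2.
\end{equation}
Testing with $W_0$ gives $\phi(x)\ge3\beta/4$. Let $W$ attain $\phi(x)$, and put
\[d(h)=\dim W-\dim(W\cap T^hW).\]
The function $d$ on $\Z$ is even and subadditive.

\medskip\noindent\textbf{Sampling.}
Let $\mathcal G$ be the set of $\bt\in D^m$ such that
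\[F_\bt(W)\ge F(W)-\gamma^2,\qquad\phi_\bt(x\pm\gamma)\le\phi(x\pm\gamma)+\gamma^2.\]
For a fixed $X$, the variable $F_\bt(X)$ has mean $F(X)$ and standard deviation at most $m^{-1/2}$. Applying this to a maximizer of $\phi(y)$ shows that the negative part of $\phi_\bt(y)-\phi(y)$ has mean at most $m^{-1/2}$. By Claim~\ref{clm:sample}, the positive part has mean $O(m^{-1/3}/\beta)$. So Markov's inequality gives $|\mathcal G|\ge|D|^m/2$ for some $m=O(\beta^{-3}\gamma^{-6})=O_\beta(\ell^6)$.

Write $\mathbf1=(1,\dots,1)$, and suppose that $\bt$ and $\bt+h\mathbf1$ both lie in $\mathcal G$. Then $F_\bt(T^hW)=F_{\bt+h\mathbf1}(W)\ge F(W)-\gamma^2$. Test $\phi_\bt(x+\gamma)$ with $W\cap T^hW$ and $\phi_\bt(x-\gamma)$ with $W+T^hW$. By supermodularity,
\[\phi_\bt(x+\gamma)+\phi_\bt(x-\gamma)\ge2\phi(x)-2\gamma^2+2\gamma\,d(h)/\kappa.\]
Together with \eqref{eq:second}, this gives $d(h)\le\Delta:=6\gamma\kappa/\beta^2$.

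\medskip\noindent\textbf{Finding the modulus.}
The translates $\mathcal G+u\mathbf1$ with $u\in[0,N)$ lie in $[0,2N)^m$. A maximal pairwise disjoint family of them thus has at most $R=\lceil2(2/\alpha)^m\rceil$ members. Colour each $u$ by a member of the family that meets $\mathcal G+u\mathbf1$. If $u$ and $u'$ have the same colour, then $d(u-u')\le2\Delta$.

Put $Q_0=(2R)^\ell$, which has the stated size. Two distinct integers $u\in[0,R^\ell]$ give the same list of colours for $u,2u,\dots,2^{\ell-1}u$. All these numbers are less than $N$. The positive difference $q\le R^\ell$ of the two integers satisfies $d(2^iq)\le2\Delta$ for $0\le i<\ell$. By binary expansion,
\[d(jq)\le2\ell\Delta\qquad\text{for all }0\le j<2^\ell.\]

Claim~\ref{clm:round} now gives a $T^q$-invariant subspace $U'$ with
\[\dim(U'+W)-\dim(U'\cap W)\le12\ell\Delta\le\beta\kappa/4.\]
Since $\theta\le x\le1$, it follows that $F(U')-\theta\dim U'/\kappa\ge\phi(x)-\beta/4\ge\beta/2$. So some $t\in D$ has $\dim(P_t\cap U')\ge\theta\dim U'+\beta\kappa/2$. Take $U=T^tU'$.
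\end{proof}

\section{From approximate duality to balanced segments}\label{sec:main}

We first combine Lemmas~\ref{lem:ad} and~\ref{lem:orbit} into a step that lowers the order.

\begin{lem}\label{lem:step}
For every $\eta>0$ there are $c,C>0$ with the following property. Let $0<\eps\le1/2$, $L=\log(1/\eps)$, $n\ge\max\{10,L\}$ and $Q_1=2^{Cn^{1/2+\eta}\sqrt L}$. Suppose that $s$ has order at most $n$, and that $\bias(s,I)\ge\eps$ for an interval with $|I|\ge Q_1$. Then for some $q\le Q_1$, every subsequence $(s_{r+qt})_{t\in\Z}$ has order at most $(1-c)n$.
\end{lem}

\begin{proof}
After a shift, $I=[0,N)$ and $s_t=\ip{b,T^tv}$ with $T\in\GL_n(\F_2)$. Put $N'=\lceil\eps N/4\rceil$. Let $t$ and $u$ be independent and uniform in $[0,N)$ and $[0,N')$. Shifting $I$ by $u$ changes the average of $(-1)^{s_t}$ by at most $2u/N\le\eps/2$. So the independent vectors $X=T^tv$ and $Y=(T^\top)^ub$ satisfy
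\[|\E(-1)^{\ip{X,Y}}|=|\E(-1)^{s_{t+u}}|\ge\eps/2.\]

Apply Lemma~\ref{lem:ad} with $\eta/2$. One of $W$ and $W^\perp$ has dimension at most $n/2$. The linear span of the corresponding coset has dimension at most $n/2+1\le0.6n$. It contains $X$ or $Y$, respectively, with probability at least $\alpha$, where $\log(1/\alpha)=O_\eta(n^{1/2+\eta/2}\sqrt L)$.

Apply Lemma~\ref{lem:orbit} with $\eta/2$ to $(T,v,N)$ or to $(T^\top,b,N')$. Since $L\le\sqrt{nL}$, both $N$ and $N'$ are large enough when $C$ is large. We obtain $q\le Q_1$ such that the orbit of $v$ under $T^q$, or that of $b$ under $(T^\top)^q$, spans a space of dimension at most $(1-c)n$. Finally
\[s_{r+qt}=\ip{(T^\top)^rb,\;T^{qt}v}=\ip{(T^\top)^{qt}b,\;T^rv},\]
so in either case every such subsequence has order at most $(1-c)n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L=\log(1/\eps)$, $n_0=n$ and $n_{i+1}=\lfloor(1-c)n_i\rfloor$. While $n_i\ge\max\{10,L\}$, apply Lemma~\ref{lem:step} to the current sequence, which has order at most $n_i$, and obtain a modulus $q_i$. By the triangle inequality, the part of the current interval in some residue class modulo $q_i$ has bias at least $\eps$. Pass to the subsequence on that class. The length of the interval decreases by a factor of at most $2q_i$.

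The bounds that Lemma~\ref{lem:step} gives for $\log(2q_i)$ add up to $O_\eta(n^{1/2+\eta}\sqrt L)$, because the $n_i$ decrease geometrically. So, for large $C$, the interval is long enough at every step.

When we stop, the order of the current sequence is at most $9$ or at most $\min\{n,L\}\le\sqrt{nL}$. Its period $p$ is therefore at most $2^{9+\sqrt{nL}}$. Hence $s$ is constant on a progression with difference $p\prod_iq_i\le Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write $s_t=\sum_ia_i\lambda_i^t$, where the $\lambda_i$ are the roots. If $q<R$, the numbers $\lambda_i^q$ are distinct and different from $1$. If $s$ were constant on $r+q\Z$, the Vandermonde determinant would force all $a_i=0$. So $s$ is not constant on any progression with $q<R$.

We may assume that the bias is nonzero. Apply Theorem~\ref{thm:main} with $\eta/2$ and $\eps=\min\{\bias(s,I),1/2\}$. Either $|I|<Q$ or $R\le Q$, and so
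\[\log\min\{|I|,R\}\le Cn^{1/2+\eta/2}\sqrt{\log(1/\eps)}.\]
Since $\bias(s,I)\le2\eps$, the corollary follows with $c=C^{-2}$.
\end{proof}

\end{document}
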